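\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}_\infty}
\newcommand{\T}{\mathbb{T}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\major}{\mathfrak{M}}
\newcommand{\minor}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
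\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}

\title[Waring and Waring--Goldbach problems in small characteristic]{Linear bounds in Waring's problem and the Waring--Goldbach problem over $\F_q[t]$ in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on sums of $k$th powers in $\F_q[t]$, with no assumption on the size of $q$ or of the characteristic $p$.

Liu and Wooley showed that $G_q(k)\ll k\log k$ in Waring's problem. We replace $\log k$ by a quantity $L_p(k)$ that depends on the base $p$ digits of $k$. It is at most $\log k$, is less than $2$ when $k<p$, and is bounded on average. As a consequence, $G_q(k)$ has average order $k$ over every finite field. We do not obtain a linear bound for every individual $k$.

We also solve the Waring--Goldbach problem in every characteristic. If $p\nmid k$ and $s\ge 8k\log k+19k$, then every polynomial of large degree satisfying the natural congruence conditions is a sum of $s$ $k$th powers of irreducible polynomials.
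\end{abstract}

\maketitle

\section{Introduction}

This paper studies how many $k$th powers are needed to represent a polynomial over a fixed finite field. The models are Waring's problem for the integers and Hua's theorem on sums of powers of primes \cite{hua}. We are mainly interested in exponents that are large compared with the field. For these, Weyl differencing breaks down because $k!=0$, and the recent geometric methods do not apply because they need $q$ to be large. We work instead with a bilinear exponential sum estimate whose saving is polynomial in the degree, whatever the characteristic (Theorem \ref{thm: bilinear}). It has the following consequences.

\begin{itemize}
\item The number of summands in Waring's problem is $O(k)$ on average over $k$, for every finite field. This is the correct order of magnitude. The bound $O(k)$ also holds for each $k$ below the characteristic.
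\item The analogue of Hua's theorem holds with $O(k\log k)$ summands, for every finite field and every exponent prime to the characteristic.
\end{itemize}

\subsection{Notation}

Let $q$ be a power of the prime $p$. We write $\A=\F_q[t]$, $\K=\F_q((1/t))$ and $|\alpha|=q^{\deg\alpha}$. The group $\T=\K/\A$ carries its Haar probability measure, and $\|\alpha\|$ is the distance from $\alpha$ to $\A$. Let $\res\alpha$ be the coefficient of $t^{-1}$ in $\alpha$, and put $e(\alpha)=\exp(2\pi i\operatorname{Tr}_{\F_q/\F_p}(\res\alpha)/p)$. Every character of $(\A,+)$ has the form $x\mapsto e(\alpha x)$.

The symbol $\E$ denotes an average over a finite set, and $\G_n=\{x\in\A:\deg x<n\}$. The average $\E_{x\in\G_n}e(\alpha x)$ is $1$ if $\|\alpha\|<q^{-n}$ and $0$ otherwise. The letter $\varpi$ denotes an irreducible polynomial. We write $\cP_d$ for the set of monic irreducibles of degree $d$, so that $q^d/(2d)\le|\cP_d|\le q^d/d$.

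For a finite field $\F$, the sums of $k$th powers form a subfield $\F^{(k)}$. The sums of $k$th powers in $\A$ form a subring $\J_k$. Statements involving $\eps$ hold for every $\eps>0$. Unless they are called absolute, implied constants may depend on $q$, $k$, $\eps$ and the number of summands.

\subsection{Waring's problem over $\F_q[t]$}

We use the formulation of Liu and Wooley \cite{lw}, in which the summands have the smallest possible degree.

\begin{definition}\label{defn: strict}
For nonzero $m\in\A$, put $P=\lceil(\deg m)/k\rceil$, unless $k\mid\deg m$ and the leading coefficient of $m$ lies outside $\F_q^{(k)}$. In that case put $P=(\deg m)/k+1$. A representation $m=x_1^k+\dots+x_s^k$ is \emph{strict} if $\deg x_i\le P$ for all $i$. Let $G_q(k)$ be the least $s$ such that every $m\in\J_k$ of sufficiently large degree has a strict representation with $s$ summands.
\end{definition}

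Taking $p$th powers shows that $G_q(pk)=G_q(k)$, so it is enough to treat $p\nmid k$. In that case $G_q(k)\ge k$ by counting (see Section \ref{sec: Waring}). The best general upper bound has been the following.

\begin{theorem}[\cite{lw}]\label{thm: LW}
One has $G_q(k)\le Ck\log k+O(k\log\log k)$, where $C=1$ if $k<p$ and $C\le 4/3$ in all cases.
\end{theorem}

Better bounds are known for the sparse family of exponents with very small digit sum, such as $k=p^b+1$. Sawin \cite{sawin} and Hase-Liu \cite{hl} obtain an asymptotic formula with $O(k)$ summands, but they require $q$ to be large in terms of $k$. Over the integers, Chow and Dietmann \cite{cd} recently proved that $G(k)\ll k$, and Davidson \cite{davidson} showed that $G(k)<6.873k$.

Their method needs a large supply of nonvanishing Taylor coefficients of $x^k$. In characteristic $p$ most binomial coefficients vanish, so we introduce a measure of how many survive.

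\begin{definition}
Let $k\ge2$ and $p\nmid k$. Let $\cJ=\{1=j_1<j_2<\dots<j_n=k\}$ be the set of $j\in[1,k]$ with $p\nmid j\binom kj$. For $y\ge1$, let $D(y)$ be the largest element of $\cJ$ not exceeding $y$. Define
\[
L_p(k)=\int_1^k\frac{dy}{yD(y)}=\sum_{i=1}^{n-1}\frac1{j_i}\log\frac{j_{i+1}}{j_i}.
\]
\end{definition}

Clearly $\log2\le L_p(k)\le\log k$. Our first main result is the following.

\begin{theorem}\label{thm: Waring}
If $k\ge2$ and $p\nmid k$, then $G_q(k)\le1200\,L_p(k)\,k$.
\end{theorem}

We have not tried to optimize the constant. The factor $L_p(k)$ is rarely large, and this gives linear bounds.

\begin{corollary}\label{cor: linear}
The following hold for every finite field, with absolute implied constants.
\begin{enumerate}[(i)]
\item If $k<p$, then $G_q(k)\le2000k$.
\item For $T,K\ge1$, one has $G_q(k)\le7200\,Tk$ for all but $O(e^{-T}K)$ exponents $k\le K$.
\item $\sum_{k\le K}G_q(k)\asymp K^2$ for $K\ge1$.
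\end{enumerate}
\end{corollary}

\begin{example}\label{eg: digits}
(1) Suppose the base $p$ expansion of $k$ has no run of $B$ zeros. Then $L_p(k)\le2+2\log(2p^B)$ by Lemma \ref{lem: digits}. For instance, $G_2(k)\ll k$ for all odd $k$ whose binary expansion has no two consecutive zeros.

(2) If $k>1$ and $k\equiv1\pmod{p^b}$, then $j_2>p^b$, so $L_p(k)\ge b\log p$.
\end{example}

\begin{remark}
We do not prove that $G_q(k)\ll k$ for every $k$. For example, if $k\equiv1\pmod{p^b}$ with $p^b$ a fixed power of $k$, then Theorem \ref{thm: Waring} does not improve on Theorem \ref{thm: LW}. Remark \ref{rem: obstruction} shows that the key estimate of the method is false for such exponents in the range that would be needed.
\end{remark}

\subsection{The Waring--Goldbach problem over $\F_q[t]$}

Sums of three irreducibles are treated by Effinger and Hayes \cite{eh}, and sums of squares of irreducibles by Car \cite{car}. Rhin \cite{rhin} estimated exponential sums over irreducibles for polynomial phases of degree less than $p$. To our knowledge, no analogue of Hua's theorem was available for general $k>p$. The next result holds for all $k$ prime to $p$, regardless of their digits.

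\begin{theorem}\label{thm: Goldbach}
Let $k\ge2$, $p\nmid k$ and $s\ge8k\log k+19k$. Suppose that $m\in\J_k$ has sufficiently large degree and that
\begin{equation}\label{eq: Hua condition}
m\equiv s\pmod\varpi\qquad\text{whenever }(|\varpi|-1)\mid k.
\end{equation}
Then $m=\varpi_1^k+\dots+\varpi_s^k$ for some irreducible polynomials $\varpi_i$, not necessarily monic, with $\deg\varpi_i\le(\deg m)/k+1$.
\end{theorem}

\begin{remark}
The hypothesis $m\in\J_k$ is necessary. Condition \eqref{eq: Hua condition} is the counterpart of Hua's congruence condition, and it is necessary if no $\varpi_i$ is one of the finitely many irreducibles occurring in it. Sums of $(pk)$th powers are $p$th powers of sums of $k$th powers, so nothing is lost by assuming $p\nmid k$.
\end{remark}

\subsection{Exponential sums of degree larger than the characteristic}

For $\lambda\in\K$, let $\rk_{n_1,n_2}(\lambda)$ be the rank of the $\F_q$-bilinear form $(u,v)\mapsto\res(\lambda uv)$ on $\G_{n_1}\times\G_{n_2}$. Both of our main results depend on the following estimate.

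\begin{theorem}\label{thm: bilinear}
Let $\phi\in\K[y]$ have leading coefficient $\lambda$ and degree $D\ge2$, with $p\nmid D$. Let $n_1,n_2\ge1$ and $\rho=\rk_{Dn_1,Dn_2}(\lambda)$. If $|a(u)|\le1$ and $|b(v)|\le1$, then
\[
\Big|\E_{u\in\G_{n_1}}\E_{v\in\G_{n_2}}a(u)b(v)e(\phi(uv))\Big|\ll_{q,D,\eps}q^{\eps(n_1+n_2)-\rho/(9D^4)}.
\]
\end{theorem}

The proof is Vinogradov's bilinear method, with the mean value theorem of Kuo, Liu and Zhao \cite{klz}. That theorem sees only exponents prime to $p$. We remove the others by writing $\phi$ in terms of additive polynomials and separable monomials, as in \cite{bl}, and absorbing the additive polynomials into the character. Ackelsberg and Bergelson \cite[Section 3]{ab} use this device over finite fields; for related work over $\F_q[t]$ see \cite{cgllw}.

L\^e, Liu and Wooley \cite{llw} proved Weyl-type estimates beyond the characteristic by a related method. We need the dependence on $D$ to be explicit and polynomial. They also announce work of Ge, L\^e and Liu on Weyl sums over irreducibles, which we have not seen and which may overlap with Proposition \ref{prop: minor}.

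The mean value argument in Section \ref{sec: moments} is the ``factors and fibres'' method of Chow and Dietmann \cite{cd}, arranged as a recursion on moments following Davidson \cite{davidson}. The Gram matrix argument, the lowering of the degree on progressions and the treatment of common factors are due to Chow and Dietmann. What we add is the restriction to degrees in $\cJ$, the estimate that makes these degrees usable above the characteristic, and the analysis of the resulting cost $L_p(k)$. The major arcs are handled in the standard way (cf.\ \cite{lw}).

\subsection{Outline of the paper}

Section \ref{sec: digits} bounds $L_p(k)$, and Section \ref{sec: bilinear} proves Theorem \ref{thm: bilinear}. The main mean value estimate is in Section \ref{sec: moments}. Section \ref{sec: arcs} treats the minor and major arcs for both problems. We prove Theorem \ref{thm: Waring} and Corollary \ref{cor: linear} in Section \ref{sec: Waring}, and Theorem \ref{thm: Goldbach} in Section \ref{sec: Goldbach}. Throughout Sections \ref{sec: digits}--\ref{sec: Goldbach} we assume $k\ge2$ and $p\nmid k$, except in the proof of Corollary \ref{cor: linear}.

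\section{Digits of the exponent}\label{sec: digits}

In this short section we show that $L_p(k)$ is large only when a long run of zero digits occurs early in $k$. Write $k=\sum_bk_bp^b$ in base $p$. Let $\mathcal B=\{b\ge1:k_b\ne0\}$, and let $r_b$ be the remainder of $k$ modulo $p^b$. If $b<b'$ lie in $\mathcal B$, then $r_{b'}\ge r_b+p^b>2r_b$. Hence
\begin{equation}\label{eq: doubling}
\sum_{b\in\mathcal B}r_b^{-1}\le2\qquad\text{and}\qquad\sum_{b\in\mathcal B}r_b^{-1/2}\le4.
\end{equation}

\begin{lemma}\label{lem: digits}
One has $L_p(k)\le2+\sum_{b\in\mathcal B}r_b^{-1}\log(2p^b/r_b)$.
\end{lemma}

\begin{proof}
By Lucas' theorem, $j\in\cJ$ if and only if the units digit of $j$ is nonzero and each digit of $j$ is at most the corresponding digit of $k$. Let $j<j'$ be consecutive elements of $\cJ$, and let $b$ be the lowest position at which $j$ and $k$ differ.

If $b=0$, then $j'=j+1\le2j$. Otherwise $b\in\mathcal B$ and $j=r_b+ip^b$ for some $i\ge0$, and $1+(i+1)p^b\in\cJ$. This gives $j'\le2j$ when $i\ge1$. When $i=0$ we have $j=r_b$ and $j'\le2p^b$, and these pairs account for the sum over $\mathcal B$. On all other intervals $[j,j')$ we have $D(y)\ge y/2$, so together they contribute at most $\int_1^\infty2y^{-2}\,dy=2$.
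\end{proof}

\begin{proposition}\label{prop: tail}
For $T\ge1$, the number of $k\le K$ with $p\nmid k$ and $L_p(k)>6T$ is $O(e^{-T}K)$, with an absolute implied constant.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: digits} and \eqref{eq: doubling}, such a $k$ has some $b\in\mathcal B$ with $\log(2p^b/r_b)>T\sqrt{r_b}$. Given $b$ and $r=r_b$, there are at most $K/p^b$ choices for $k$, because $k\ge p^b$. Summing over the $b$ with $p^b>\frac r2e^{T\sqrt r}$, and then over $r$, gives at most $4K\sum_{r\ge1}r^{-1}e^{-T\sqrt r}\ll e^{-T}K$.
\end{proof}

\section{Bilinear exponential sum bound}\label{sec: bilinear}

We now prove Theorem \ref{thm: bilinear}. Put $\mathcal D=\{1\le j\le D:p\nmid j\}$ and $\kappa=\sum_{j\in\mathcal D}j$. We use the following case of Vinogradov's mean value theorem.

\begin{theorem}[{\cite[Theorem 1.1]{klz}; cf.\ \cite[Section 2]{llw}}]\label{thm: VMVT}
Let $w=D(D+1)$. The system $x_1^j+\dots+x_w^j=x_{w+1}^j+\dots+x_{2w}^j$ $(j\in\mathcal D)$ has $O_{q,D,\eps}(q^{(2w-\kappa+\eps)n})$ solutions with $x_i\in\G_n$.
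\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: bilinear}]
We may assume $\phi(0)=0$. Group the monomials of $\phi$ by the part of the exponent prime to $p$. This gives $\phi(y)=\sum_{j\in\mathcal D}\eta_j(y^j)$ with each $\eta_j$ additive, and $\eta_D(y)=\lambda y$. Each map $y\mapsto e(\eta_j(y))$ is a character of $\A$. So there are $\gamma_j\in\K$, with $\gamma_D=\lambda$, such that
\[
e(\phi(y))=e\Big(\sum_{j\in\mathcal D}\gamma_jy^j\Big)\qquad(y\in\A).
\]

For $i=1,2$, let $\nu_i$ be the distribution of the vector $\big(\sum_{l\le w}(x_l^j-x_{w+l}^j)\big)_{j\in\mathcal D}$ when the $x_l$ are independent and uniform in $\G_{n_i}$. It is supported on $\Omega_i=\prod_{j\in\mathcal D}\G_{jn_i}$, which has $q^{\kappa n_i}$ elements. By the Cauchy--Schwarz inequality and Theorem \ref{thm: VMVT},
\[
\max\nu_i=\nu_i(0)\ll q^{\eps n_i}/|\Omega_i|.
\]
Let $S$ be the average to be bounded. Applying H\"older's inequality in $u$ and expanding the power gives
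\[
|S|^{2w}\le\sum_{\xi\in\Omega_2}\nu_2(\xi)\Big|\E_{u\in\G_{n_1}}e\Big(\sum_j\gamma_ju^j\xi_j\Big)\Big|.
\]
A second application gives
\[
|S|^{4w^2}\le\nu_2(0)\sum_{\xi\in\Omega_2}\Big|\E_{u\in\G_{n_1}}e\Big(\sum_j\gamma_ju^j\xi_j\Big)\Big|^{2w}
=\nu_2(0)\sum_{\zeta\in\Omega_1}\nu_1(\zeta)\sum_{\xi\in\Omega_2}e\Big(\sum_j\gamma_j\zeta_j\xi_j\Big).
\]
The last sum over $\xi$ is $0$ or $|\Omega_2|$. It vanishes unless $\|\lambda\zeta_D\|<q^{-Dn_2}$, and this holds for a proportion $q^{-\rho}$ of $\zeta\in\Omega_1$. Hence $|S|^{4w^2}\ll q^{\eps(n_1+n_2)-\rho}$. Finally, $4w^2\le9D^4$.
\end{proof}

\begin{corollary}\label{cor: Weyl}
Let $\phi$, $D$ and $\lambda$ be as in Theorem \ref{thm: bilinear}, and let $N\ge2n\ge2$. Then
\[
\Big|\E_{y\in\G_N}e(\phi(y))\Big|\ll_{q,D,\eps}q^{\eps n-\rk_{Dn,Dn}(\lambda)/(9D^4)}.
\]
\end{corollary}

\begin{proof}
The average equals $\E_{y\in\G_N}\E_{u,v\in\G_n}e(\phi(y+uv))$. Translation does not change the leading term of $\phi$, so we may apply Theorem \ref{thm: bilinear} for each $y$.
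\end{proof}

The rank is controlled by rational approximation.

\begin{lemma}\label{lem: rank}
Let $\rho=\rk_{n_1,n_2}(\lambda)$.
\begin{enumerate}[(1)]
\item If $\lambda=a/g$ in lowest terms and $\deg g\le\min(n_1,n_2)$, then $\rho=\deg g$.
\item If $\rho<\min(n_1,n_2)$, then there is $g\ne0$ with $\deg g\le\rho$ and $\|g\lambda\|<q^{\rho+1-n_1-n_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we may assume $n_1\le n_2$. The left kernel $W=\{u\in\G_{n_1}:\|\lambda u\|<q^{-n_2}\}$ has dimension $n_1-\rho$. In case (1), $\|\lambda u\|$ is either $0$ or at least $|g|^{-1}$. So $W$ consists of the multiples of $g$ in $\G_{n_1}$, as required.

In case (2), let $g$ be a nonzero element of $W$ of least degree, and let $a$ be the polynomial part of $g\lambda$. Then $\deg g\le\rho$, and $(a,g)=1$ by minimality. Let $g'\in W$, and let $a'$ be the polynomial part of $g'\lambda$. Then
\[
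|ga'-g'a|=|g'(g\lambda-a)-g(g'\lambda-a')|<1,
\]
so $(g',a')=(hg,ha)$ for some $h\in\A$. Since $\dim W=n_1-\rho$, some such $h$ has degree at least $n_1-\rho-1$. The claim now follows from $|h||g\lambda-a|<q^{-n_2}$.
\end{proof}

\section{Moments of sums over products of irreducibles}\label{sec: moments}

Put $R=k^{22}$. For a large integer $d$, let $Z=q^d$ and
\[
F_j(\alpha)=\E_{\varpi_1,\dots,\varpi_j\in\cP_d}e\big(\alpha(\varpi_1\cdots\varpi_j)^k\big)\qquad(0\le j\le R).
\]
This section proves the following nearly optimal mean value estimate.

\begin{theorem}\label{thm: moment}
There is an integer $r\le19k+1134\,L_p(k)k$ such that $\int_\T|F_R|^r\,d\alpha\ll Z^{R(-k+3k^{-20})}$.
\end{theorem}

We begin with a bound for short sums to moduli dividing a $k$th power. This is where $\cJ$ enters.

\begin{lemma}\label{lem: short sum}
Let $D\in\cJ$ with $2\le D\le k^{1/3}$, and let $N\ge8$. Let $u\ne0$ satisfy $\deg u^k\le DN/4$. If $g\mid u^k$, $\deg g>N$ and $(a,g)=1$, then
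\[
\Big|\E_{x\in\G_N}\ind_{(x,u)=1}\,e(ax^k/g)\Big|\ll q^{-N/(30D^5)}.
\]
\end{lemma}

\begin{proof}
For each monic $\varpi\mid u$, let $i_\varpi\ge0$ be the exponent of $\varpi$ in $g$, and put $l_\varpi=\lfloor i_\varpi/(D+1)\rfloor+1$. Let $B=\prod_{\varpi\mid u}\varpi^{l_\varpi}$. Then $g\mid B^{D+1}$ and
\[
\deg B\le\frac{\deg g}{D+1}+\deg u\le\frac N2.
\]
Write $x=x_0+By$ with $x_0\in\G_{\deg B}$ and $y\in\G_{N-\deg B}$. The coprimality condition involves only $x_0$, so fix $x_0$ prime to $u$.

In $a(x_0+By)^k/g$, the terms of degree greater than $D$ in $y$ have coefficients in $\A$ and may be dropped. The coefficient of $y^D$ is $\lambda=\binom kDax_0^{k-D}B^D/g$. Since $p\nmid\binom kD$, its denominator in lowest terms is $g_1=\prod_\varpi\varpi^{\max(0,\,i_\varpi-Dl_\varpi)}$. We have
\[
\frac{i_\varpi}{D+1}-D\le i_\varpi-Dl_\varpi\le\frac{i_\varpi}{D+1}.
\]
Also $D\deg u\le D^2N/(4k)\le N/(2D+2)$, because $D^3\le k$. Therefore
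\[
\frac N{3D}\le\frac N{2D+2}\le\deg g_1\le\frac N4.
\]
Take $n=\lfloor N/4\rfloor$. Then $\rk_{Dn,Dn}(\lambda)=\deg g_1$ by Lemma \ref{lem: rank}(1). Since $p\nmid D$, Corollary \ref{cor: Weyl} bounds the average over $y$ by $O(q^{\eps N-N/(27D^5)})$.
\end{proof}

Next we bound the large values of an exponential sum on a fibre of the map $\alpha\mapsto u^k\alpha$.

\begin{proposition}\label{prop: fibre}
Let $u$ be a product of at most $R$ irreducibles, and let $N$ be large. Let $H(\alpha)=\E_{x\in\G_N}c(x)e(\alpha x^k)$, where $|c|\le1$ and $c$ is supported on polynomials prime to $u$. Let $\beta\in\T$ and $\mathcal F\subseteq\{\alpha\in\T:u^k\alpha=\beta\}$. Then $\sum_{\alpha\in\mathcal F}|H(\alpha)|^2\ll1$ in each of the following cases:
\begin{enumerate}[(1)]
\item $\deg u^k\le N$;
\item $\deg u^k\le DN/4$ for some $D\in\cJ$ with $2\le D\le k^{1/3}$, and $|H(\alpha)|\ge q^{-N/(70D^5)}$ for all $\alpha\in\mathcal F$.
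\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma$ be the sum in question. Put $\theta_\alpha=\overline{H(\alpha)}$ for $\alpha\in\mathcal F$, and $\theta_\alpha=0$ otherwise. Then $\Sigma=\E_xc(x)\sum_\alpha\theta_\alpha e(\alpha x^k)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq: Gram}
\Sigma^2\le\sum_{\alpha,\alpha'}\theta_\alpha\overline{\theta_{\alpha'}}\,\Phi(\alpha-\alpha'),\qquad\text{where }\Phi(\gamma)=\E_{x\in\G_N}\ind_{(x,u)=1}\,e(\gamma x^k).
\end{equation}
Each difference $\alpha-\alpha'$ is a fraction whose denominator divides $u^k$.

For monic $g\mid u^k$ with $\deg g\le N$, let $\Sigma_g$ be the part of the sum in \eqref{eq: Gram} with $g(\alpha-\alpha')=0$. Let $\alpha_0$ run over representatives of the fibre modulo $g^{-1}\A$. Then
\[
\Sigma_g=\sum_{\alpha_0}\E_{x\in\G_N}\ind_{(x,u)=1}\Big|\sum_{a\bmod g}\theta_{\alpha_0+a/g}\,e(ax^k/g)\Big|^2.
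\]
Here $x$ is uniformly distributed modulo $g$. Since $p\nmid k$, Hensel's lemma shows that a residue modulo $g$ is the $k$th power of at most $k^R$ units. Parseval's identity modulo $g$ therefore gives $0\le\Sigma_g\le k^R\Sigma$.

The pairs whose difference has denominator exactly $g$ contribute $\sum_{g'\mid g}\mu(g/g')\Sigma_{g'}$, and $u^k$ has at most $(k+1)^R$ monic divisors. So the pairs with denominator of degree at most $N$ contribute $O(\Sigma)$ in total. This proves the result in case (1).

In case (2), Lemma \ref{lem: short sum} bounds the contribution of the remaining pairs by a constant times
\[
q^{-N/(30D^5)}\Big(\sum_\alpha|\theta_\alpha|\Big)^2\le q^{-N/(30D^5)+N/(35D^5)}\,\Sigma^2.
\]
For large $N$ this contribution is at most $\Sigma^2/2$, and again $\Sigma\ll1$.
\end{proof}

\begin{remark}\label{rem: obstruction}
The dependence on the digits of $k$ cannot be removed from Proposition \ref{prop: fibre}. Let $k=1+p^bk'$ with $b,k'\ge1$, and let $u$ be irreducible with $\deg u^k=4N$. Let $c$ be the indicator of those $x$ prime to $u$ that contain no monomial $t^i$ with $i\equiv-1\pmod{p^b}$. For such $x$ and $\alpha=(a/u^{k'})^{p^b}$, the series $\alpha x^k$ is $x$ times a $p^b$th power, so its residue is $0$. Hence $H(\alpha)\asymp q^{-N/p^b}$ at $|u|^{k'}$ points of the fibre over $0$, and $\sum|H(\alpha)|^2$ over these points is unbounded as $N\to\infty$. Thus, even when $\deg u^k$ is only $4N$, the conclusion fails at a threshold of size $q^{-N/p^b}$.
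\end{remark}

Put $I_j(r)=Z^{kj}\int_\T|F_j|^r\,d\alpha$. We call a pair $(r,\delta)$ \emph{admissible} if
\[
I_j(r)\ll Z^{\delta kj+k^2+\eps}\qquad(0\le j\le R).
\]
Since $|F_j|\le1$, the pair $(k,1)$ is admissible.

\begin{lemma}\label{lem: step}
Let $(r,\delta)$ be admissible, with $r\ge k$ and $0<\delta\le1$. Let $D\in\cJ$ with $D\le\min(k^{1/3},\delta^{-1/7})$. Then $(r+2,\delta')$ is admissible, where $\delta'=(1-D/(8k))\delta$.
\end{lemma}

\begin{proof}
We bound $I_j(r+2)$ by induction on $j$. The bound is trivial for $j\le k$, so let $j>k$. Put
\[
h=\big\lfloor\max(1,D/4)\,j/k\big\rfloor,\qquad\text{so that}\qquad Dj/(8k)\le h\le j.
\]
Let $u$ be the product of $h$ independent uniform elements of $\cP_d$. Then
\begin{equation}\label{eq: self-similar}
F_j(\alpha)=\E_uF_{j-h}(u^k\alpha).
\end{equation}
Let $H_u$ be obtained from $F_j$ by deleting the terms in which some $\varpi_i$ divides $u$. We cover $\T$ by three sets and bound the contribution of each to $I_j(r+2)$.

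\medskip
\underline{Set 1}: $|H_u(\alpha)|<|F_j(\alpha)|/2$ for some $u$.

By inclusion--exclusion, $F_j(\alpha)-H_u(\alpha)$ is a sum of $O(1)$ terms of the form $\pm|\cP_d|^{-i}F_{j-i}((\varpi_1\cdots\varpi_i)^k\alpha)$ with $1\le i\le j$. So on this set
\[
|F_j(\alpha)|^{r+2}\ll\sum_{i=1}^j|\cP_d|^{-i(r+2)}\sum_{\varpi_1,\dots,\varpi_i\in\cP_d}\big|F_{j-i}((\varpi_1\cdots\varpi_i)^k\alpha)\big|^{r+2}.
\]
Multiplication by a nonzero polynomial preserves the measure on $\T$. Hence the contribution is
\[
\ll\sum_{i=1}^jZ^{ki}|\cP_d|^{-i(r+1)}I_{j-i}(r+2).
\]
Since $r+1>k$, this is acceptable by the inductive hypothesis.

\medskip
\underline{Set 2}: $|F_j(\alpha)|<Z^{-j/(80D^5)}$. (When $D\le4$ we take this set to be empty.)

The contribution is at most $Z^{-j/(40D^5)}I_j(r)$. For $D\ge5$ we have $1/(40D^5)\ge1/(8D^6)\ge D\delta/8$, so this is $O(Z^{\delta'kj+k^2+\eps})$.

\medskip
\underline{Set 3}: the set $Y$ of all remaining $\alpha$.

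By \eqref{eq: self-similar} and H\"older's inequality, for $\alpha\in Y$ we have
\[
|F_j(\alpha)|^{r+2}\le4\E_u|F_{j-h}(u^k\alpha)|^r\,|H_u(\alpha)|^2.
\]
Let $N=jd+1$. A polynomial arises as a product $\varpi_1\cdots\varpi_j$ in at most $j!$ ways. So $H_u=CH$, where $H$ has the form in Proposition \ref{prop: fibre} and $C=j!\,q^N|\cP_d|^{-j}\ll Z^\eps$.

If $D\le4$, then $\deg u^k\le N$. If $D\ge5$, then $\deg u^k\le DN/4$, and for large $d$ every $\alpha\in Y$ satisfies
\[
|H(\alpha)|\ge Z^{-j/(80D^5)}/(2C)\ge q^{-N/(70D^5)}.
\]
In either case, Proposition \ref{prop: fibre} gives $\sum_{\alpha\in Y,\,u^k\alpha=\beta}|H_u(\alpha)|^2\ll Z^\eps$ for every $\beta$. Each fibre has $Z^{kh}$ points. Integrating over $\beta$, we find that the contribution of $Y$ is
\[
\ll Z^{kj-kh+\eps}\int_\T|F_{j-h}(\beta)|^r\,d\beta=Z^\eps I_{j-h}(r)\ll Z^{\delta k(j-h)+k^2+2\eps}.
\]
Since $\delta k(j-h)\le\delta'kj$, this completes the induction.
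\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: moment}]
Start from the pair $(k,1)$. As long as $\delta>k^{-21}$, apply Lemma \ref{lem: step} with $D=D(\delta^{-1/63})$, which satisfies its hypotheses. Each step increases $\tau=\log(1/\delta)$ by at least $D(e^{\tau/63})/(8k)$. So for each integer $n\ge0$, at most $9k/D(e^{n/63})$ steps begin with $\tau\in[n,n+1)$. The function $D$ is nondecreasing, so the total number of steps is at most
\[
9k\Big(1+\int_0^{21\log k}\frac{d\tau}{D(e^{\tau/63})}\Big)\le9k\big(1+63L_p(k)\big).
\]
We end with an admissible pair in which $r\le19k+1134L_p(k)k$ and $\delta\le k^{-21}$. Now take $j=R$, and note that $\delta kR+k^2\le2k^{-20}R$.
\end{proof}

\section{Minor and major arcs}\label{sec: arcs}

Let $P$ be a large integer, and put $Q=\lfloor P/20\rfloor$ and $\sigma=1/(800k^4)$. Define
\[
f(\alpha)=\E_{x\in\G_{P+1}}e(\alpha x^k),\qquad f_*(\alpha)=\frac P{(q-1)q^P}\sum_{\deg\varpi=P}e(\alpha\varpi^k),
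\]
where the second sum includes the non-monic irreducibles. Both functions are bounded by $1$.

The major arcs $\major$ consist of the points $a/g+\beta$ with $g$ monic, $\deg a<\deg g\le Q$, $(a,g)=1$ and $|\beta|<q^{Q-kP-1}$. These arcs are disjoint. The minor arcs are $\minor=\T\setminus\major$.

\begin{proposition}\label{prop: minor}
For $\alpha\in\minor$, one has $|f(\alpha)|+|f_*(\alpha)|\ll q^{-\sigma P}$.
\end{proposition}

\begin{proof}
We first record two bounds for ranks. If $n_1+n_2\ge kP+2$, then
\begin{equation}\label{eq: rank II}
\rk_{n_1,n_2}(\alpha)\ge\min(n_1,n_2,Q),
\end{equation}
since otherwise Lemma \ref{lem: rank}(2) would place $\alpha$ in $\major$. Next, if $\ell\ne0$, $k\deg\ell\le Q/2$ and $n=\lfloor(P-\deg\ell)/2\rfloor$, then
\begin{equation}\label{eq: rank I}
\rk_{kn,kn}(\ell^k\alpha)\ge Q/2.
\end{equation}
Otherwise the same lemma places $\alpha$ within $q^{Q/2+1+k-kP}$ of a fraction whose denominator $g\ell^k$ has degree at most $Q$. This again gives $\alpha\in\major$.

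The bound for $f$ follows from \eqref{eq: rank I} with $\ell=1$ and Corollary \ref{cor: Weyl}.

The set $\minor$ is invariant under $\F_q^\times$, and proper prime powers are negligible. So for $f_*$ it suffices to bound $\sum\Lambda(x)e(\alpha x^k)$ over monic $x$ of degree $P$, where $\Lambda$ is the von Mangoldt function. Let $U=\lfloor Q/(4k)\rfloor$. On monic polynomials of degree greater than $U$, Vaughan's identity reads
\[
\Lambda=\mu_{\le U}*\deg{}-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*(\Lambda_{>U}*1),
\]
where the subscripts restrict the degree. The first two terms contribute
\[
\ll P\sum_{\deg\ell\le2U}\Big|\sum_{\deg y=P-\deg\ell}e(\alpha\ell^ky^k)\Big|\ll q^{P+\eps P-Q/(18k^4)}
\]
by \eqref{eq: rank I} and Corollary \ref{cor: Weyl}. Here $\ell$ and $y$ are monic.

The third term gives at most $P$ bilinear sums with coefficients bounded by $P$. In each of them the two variables have fixed degrees $b_1,b_2>U$ with $b_1+b_2=P$. By \eqref{eq: rank II}, $\rk_{k(b_1+1),k(b_2+1)}(\alpha)\ge Q/4$. So Theorem \ref{thm: bilinear} bounds their total by $O(q^{P+\eps P-Q/(36k^4)})$. Since $36\cdot20<800$, the result follows.
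\end{proof}

The local conditions are supplied by the following lemma.

\begin{lemma}\label{lem: local}
Let $\F$ be a finite field of characteristic $p$, and let $s\ge3k$. Every element of $\F^{(k)}$ is a sum of $s$ $k$th powers, not all zero. If $(|\F|-1)\nmid k$, then all of them may be taken nonzero.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of nonzero $k$th powers. If $(|\F|-1)\mid k$, then $\Gamma=\{1\}$, $\F^{(k)}=\F_p$ and $p\le k+1$, so the claim is clear.

Otherwise $\Gamma\ne\{1\}$. The $i$-fold sumset $\Gamma_i=\Gamma+\dots+\Gamma$ is a union of at most $k$ multiplicative cosets of $\Gamma$, possibly together with $0$. So $|\Gamma_i|$ takes at most $2k$ values, and it is nondecreasing in $i$. If $|\Gamma_{i+1}|=|\Gamma_i|$, then $\Gamma_i$ is invariant under translation by $\Gamma-\Gamma$. The additive group generated by $\Gamma-\Gamma$ is a nonzero ideal of the field $\F^{(k)}$, so then $\Gamma_i=\F^{(k)}$. Hence $\Gamma_i=\F^{(k)}$ for all $i\ge2k$.
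\end{proof}

For $m\in\A$ with $\deg m\le kP$, the \emph{residues} of $m$ will mean its classes modulo all irreducibles, together with its coefficient of $t^{kP}$. Each residue lies in a finite field.

\begin{proposition}\label{prop: major}
Fix $s\ge3k$, and let $P$ be large. The following hold uniformly for $\deg m\le kP$.
\begin{enumerate}[(1)]
\item If every residue of $m$ is a sum of $k$th powers, then $\int_\major f(\alpha)^se(-m\alpha)\,d\alpha\gg q^{-kP}$.
\item If every residue of $m$ is a sum of exactly $s$ nonzero $k$th powers, then $\int_\major f_*(\alpha)^se(-m\alpha)\,d\alpha\gg q^{-kP}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $a/g+\beta\in\major$. The value $e(\beta x^k)$ depends only on the top $Q$ coefficients of $x\in\G_{P+1}$, and these are independent of $x\bmod g$. Thus $f(a/g+\beta)=S(a/g)f(\beta)$, where $S(a/g)=\E_{x\bmod g}e(ax^k/g)$. The integral therefore equals $\mathfrak I\cdot\sum_{\deg g\le Q}A(g)$, where
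\[
\mathfrak I=\int_{|\beta|<q^{Q-kP-1}}f(\beta)^se(-m\beta)\,d\beta,\qquad A(g)=\sum_{\substack{a\bmod g\\(a,g)=1}}S(a/g)^se(-am/g).
\]

By orthogonality, $\mathfrak I$ is $q^{Q-kP-1}$ times the probability that $x_1^k+\dots+x_s^k$ and $m$ agree in the coefficients of $t^{kP},\dots,t^{kP-Q+1}$. By Lemma \ref{lem: local}, with probability at least $q^{-s}$ the first of these coefficients agrees and some $x_i$ has degree $P$. Since $p\nmid k$, the other $Q-1$ coefficients are then uniformly distributed, by Hensel's lemma at infinity. So $\mathfrak I\ge q^{-kP-s}$.

The function $A$ is multiplicative. Let $\varpi\nmid a$. The bound for Gauss sums gives $|S(a/\varpi)|\le(k-1)|\varpi|^{-1/2}$. For $i\ge2$, the substitution $x\mapsto x+\varpi^{i-1}y$ shows that the units contribute nothing to $S(a/\varpi^i)$. Hence $S(a/\varpi^i)=|\varpi|^{-1}S(a/\varpi^{i-k})$, where the last factor is $1$ if $i\le k$. It follows that
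\begin{equation}\label{eq: complete sums}
|S(a/\varpi^i)|\le2k|\varpi|^{-i/k}\qquad\text{and}\qquad|A(\varpi^i)|\le(2k)^s|\varpi|^{-2i}.
\end{equation}
Thus $\sum_g|g|^{1/2}|A(g)|\ll1$, and
\[
\sum_{\deg g\le Q}A(g)=\prod_\varpi\chi_\varpi+O(q^{-Q/2}),\qquad\text{where }\chi_\varpi=\sum_{i\ge0}A(\varpi^i)=1+O(|\varpi|^{-2}).
\]
By orthogonality, $\chi_\varpi$ is the limit as $i\to\infty$ of $|\varpi|^i$ times the probability that $x_1^k+\dots+x_s^k\equiv m\pmod{\varpi^i}$. Lemma \ref{lem: local} and Hensel's lemma give $\chi_\varpi\ge|\varpi|^{1-s}$. So the product is $\gg1$, which proves (1).

(2) We use the prime number theorem of Hayes \cite{hayes}, with the error term given by Weil's Riemann hypothesis (see \cite{hsu}). For $\deg g\le Q$, it states that the number of irreducibles of degree $P$ with given top $Q$ coefficients, in a given unit class modulo $g$, is
\[
\frac{q^{P+1-Q}}{P\varphi(g)}+O(q^{P/2}).
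\]
Hence, on $\major$,
\[
f_*(a/g+\beta)=S_*(a/g)\E_{\deg x=P}e(\beta x^k)+O(Pq^{2Q-P/2}),
\]
where $S_*(a/g)$ is the average of $e(ax^k/g)$ over the units modulo $g$. The measure of $\major$ is $O(q^{3Q-kP})$, so the error contributes $O(Pq^{5Q-P/2-kP})=o(q^{-kP})$.

We have $|S_*(a/\varpi)|\le2k|\varpi|^{-1/2}$, and $S_*(a/\varpi^i)=0$ for $i\ge2$. So \eqref{eq: complete sums} holds with $S_*$ in place of $S$. The proof of (1) now applies with every variable restricted to be a unit at the place in question. The hypothesis on $m$ takes the place of Lemma \ref{lem: local}.
\end{proof}

\section{Linear bounds in Waring's problem}\label{sec: Waring}

We now combine Theorem \ref{thm: moment} with the estimates of Section \ref{sec: arcs}.

\begin{proof}[Proof of Theorem \ref{thm: Waring}]
Let $P$ be large, and let $m$ have degree at most $kP$. Suppose that every residue of $m$ is a sum of $k$th powers. This holds when $m\in\J_k$ has large degree and $P$ is as in Definition \ref{defn: strict}.

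Take $d=\lfloor P/R\rfloor$, and let $r$ be as in Theorem \ref{thm: moment}. By orthogonality, $m$ is a sum of $3k+r$ $k$th powers of elements of $\G_{P+1}$ provided that
\begin{equation}\label{eq: count}
\int_\T f(\alpha)^{3k}F_R(\alpha)^re(-m\alpha)\,d\alpha\ne0.
\end{equation}

The function $F_R(\alpha)^r$ is an average of characters $e(\alpha v)$, in which each $v$ is a sum of $k$th powers of elements of $\G_{P+1}$. Every residue of $m-v$ is again a sum of $k$th powers, since such sums form a field. So the major arcs contribute $\gg q^{-kP}$ by Proposition \ref{prop: major}(1).

Since $Z^R\asymp q^P$, Proposition \ref{prop: minor} and Theorem \ref{thm: moment} show that the minor arcs contribute
\[
\ll q^{(-3k\sigma-k+3k^{-20})P}=o(q^{-kP}).
\]
Here we used $k\sigma=1/(800k^3)>k^{-20}$. This proves \eqref{eq: count}. Finally, $L_p(k)\ge\log2$ gives
\[
3k+r\le22k+1134L_p(k)k\le1200L_p(k)k.\qedhere
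\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: linear}]
Note that $G_q(1)=1$. If $2\le k<p$, then $\cJ=\{1,\dots,k\}$ and $L_p(k)\le\sum_jj^{-2}<5/3$. This gives (i).

For (ii), write $k=p^vk'$ with $p\nmid k'$, so that $G_q(k)=G_q(k')$. By Theorem \ref{thm: Waring} and Proposition \ref{prop: tail}, the number of exceptions is $\ll\sum_{v\ge0}e^{-T}K/p^v\ll e^{-T}K$. Summing (ii) over integers $T$ gives the upper bound in (iii).

For the lower bound it suffices to show that $G_q(k)\ge k$ when $k\ge2$ and $p\nmid k$. If $|\F|\ge k^2$, then $\F$ has more than $|\F|^{1/2}-1$ nonzero $k$th powers, so $\F^{(k)}=\F$. Applying the proof of Theorem \ref{thm: Waring} with $P$ large, we see that $\J_k$ contains every polynomial divisible by all $\varpi$ with $|\varpi|<k^2$. Hence $\J_k$ has $\gg q^{kP}$ elements of degree less than $kP$. Their strict representations use only elements of $\G_{P+1}$. So $q^{(P+1)G_q(k)}\gg q^{kP}$ for all large $P$, and $G_q(k)\ge k$.
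\end{proof}

\section{Sums of powers of irreducible polynomials}\label{sec: Goldbach}

The sums $F_j$ are not available when the variables must be irreducible. We replace Theorem \ref{thm: moment} by the classical method of diminishing ranges, which costs a factor $\log k$ but does not depend on the digits of $k$.

\begin{proof}[Proof of Theorem \ref{thm: Goldbach}]
Let $P=\lfloor(\deg m)/k\rfloor+1$ and $l=\lceil k\log(1/\sigma)\rceil$. Put $P_1=P-1$, and let $P_{i+1}$ be the largest integer with $kP_{i+1}<(k-1)P_i$. Define
\[
V(\alpha)=\prod_{i=1}^l\ \E_{\varpi\in\cP_{P_i}}e(\alpha\varpi^k).
\]
Let $x\ne y$ be monic of degree $P_i$. Then $(x^k-y^k)/(x-y)$ has leading term $kt^{(k-1)P_i}$, so $\deg(x^k-y^k)>kP_{i+1}$. It follows that the sums $\varpi_1^k+\dots+\varpi_l^k$ with $\varpi_i\in\cP_{P_i}$ are distinct. Also
\[
\sum_{i\le l}P_i=kP\big(1-(1-1/k)^l\big)+O(1)\ge kP(1-\sigma)-O(1).
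\]
Therefore
\begin{equation}\label{eq: diminishing}
\int_\T|V|^2\,d\alpha=\prod_{i\le l}|\cP_{P_i}|^{-1}\ll q^{(-k+k\sigma+\eps)P}.
\end{equation}

Choose an integer $s_1\in[3k,4k]$. If $(q-1)\mid k$, then $p\le k+1$, and we take $s_1$ divisible by $p$. We have
\[
s_1+2l\le4k+2k\log(800k^4)+2\le8k\log k+19k,
\]
so $s_2=s-s_1-2l$ is nonnegative. Fix $\varpi_0\in\cP_{P-1}$. It suffices to prove that
\[
\int_\T f_*(\alpha)^{s_1}V(\alpha)^2e\big((s_2\varpi_0^k-m)\alpha\big)\,d\alpha\ne0.
\]
By Proposition \ref{prop: minor} and \eqref{eq: diminishing}, the minor arcs contribute $O(q^{(-k-2k\sigma+\eps)P})=o(q^{-kP})$.

The contribution of the major arcs is an average of the integrals $\int_\major f_*(\alpha)^{s_1}e(-(m-v)\alpha)\,d\alpha$. Here each $v$ is a sum of $s-s_1$ $k$th powers of irreducibles whose degrees are large and less than $P$. We check that every residue of $m-v$ is a sum of exactly $s_1$ nonzero $k$th powers.

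\begin{itemize}
\item If $(|\varpi|-1)\nmid k$, this holds modulo $\varpi$ by Lemma \ref{lem: local}, because $m-v\in\J_k$.
\item If $(|\varpi|-1)\mid k$, then each summand of $v$ is $1$ modulo $\varpi$. So $m-v\equiv s_1\pmod\varpi$ by \eqref{eq: Hua condition}.
\item The coefficient of $t^{kP}$ in $m-v$ is $0$. This is a sum of $s_1$ nonzero $k$th powers by Lemma \ref{lem: local} if $(q-1)\nmid k$, and because $p\mid s_1$ otherwise.
\end{itemize}
By Proposition \ref{prop: major}(2), the major arcs contribute $\gg q^{-kP}$. This completes the proof.
\end{proof}

\end{document}
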